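\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathfrak m}
\newcommand{\sfd}{\mathsf d}
\newcommand{\sfP}{\mathsf P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\rmI}{\mathrm I}
\newcommand{\cP}{\mathscr P}
\newcommand{\wg}[1]{|\mathrm D #1|_w}
\newcommand{\Lap}{\boldsymbol\Delta}
\newcommand{\Lb}{\mathrm{Lip}_b(X)}
\newcommand{\BE}{\mathsf{BE}}
\newcommand{\CD}{\mathsf{CD}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ent}{Ent}
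\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title[Convexity of the entropy from nonlinear heat flows]{From the Bakry--\'Emery estimate to convexity of the entropy\\ without linearity of the heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Bakry--\'Emery gradient estimate, together with the Sobolev-to-Lipschitz property, implies the curvature condition of Lott, Sturm and Villani, whether or not the heat flow is linear. The criterion is also necessary. It applies to every complete separable metric space with a probability measure of full support, and in finite dimension it characterizes the entropic curvature-dimension condition. In particular, a length space satisfies $\CD(K,\infty)$ exactly when its heat flow obeys the logarithmic Harnack inequality. The proof rests on a dual form of the evolution variational inequality, which remains true when the usual form fails.
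\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A lower bound $K$ on the Ricci curvature of a metric measure space $(X,\sfd,\m)$ can be expressed in two ways. The condition $\CD(K,\infty)$ of Lott--Villani \cite{LV} and Sturm \cite{St} asks for $K$-convexity of the entropy along Wasserstein geodesics. The Bakry--\'Emery condition asks that the heat flow $\sfP$ satisfy
\begin{equation}\label{eq:linearBE}
\wg{\sfP_tf}^2\le \e^{-2Kt}\,\sfP_t\big(\wg f^2\big).
\end{equation}
If the Cheeger energy is quadratic, so that $\sfP$ is linear, the two conditions are equivalent under a compatibility assumption between energy and distance, the Sobolev-to-Lipschitz property. Ambrosio, Gigli and Savar\'e derived \eqref{eq:linearBE} from convexity in \cite{AGS2} and proved the converse in \cite{AGS3}. Dimension bounds were included in \cite{EKS,AMS}, and Ambrosio, Erbar and Savar\'e \cite{AES} treated extended spaces.

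Convexity of the entropy, however, also holds on normed spaces and on Finsler manifolds \cite{Oh1}, where $\sfP$ is nonlinear. On compact smooth Finsler manifolds Ohta and Sturm \cite{OS2} found the right replacement for \eqref{eq:linearBE}: on the right-hand side the flow has to be linearized along the solution. Ohta \cite{Oh2} showed that this estimate characterizes the curvature bound. Both arguments use the Bochner formula and the Ricci curvature of the smooth structure. To our knowledge it has remained open whether the heat flow characterizes $\CD(K,\infty)$ on general spaces. The obstruction is that the nonsmooth proofs obtain convexity from an evolution variational inequality (EVI). The EVI for $\sfP$ implies contraction in the Wasserstein distance, and this fails already on non-Euclidean Minkowski spaces \cite{OS1}.

We solve this problem for spaces of finite mass. Let $\sfP^f_tg$ denote a weak$^*$ limit point of $(\sfP_t(f+hg)-\sfP_tf)/h$ as $h\downarrow0$. Such limit points always exist for bounded $g$. Our main result, Theorem~\ref{thm:main}, says that the Sobolev-to-Lipschitz property and
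\begin{equation}\label{eq:introBE}
\wg{\sfP_tf}^2\le \e^{-2Kt}\,\sfP^f_t\big(\wg f^2\big)
\end{equation}
imply $\CD(K,\infty)$, and that these assumptions are necessary. On length spaces $\CD(K,\infty)$ is also equivalent to the logarithmic Harnack inequality
\begin{equation}\label{eq:logH}
\sfP_t(\log f)(x)\le\log\sfP_tf(y)+\frac{\sfd^2(x,y)}{4\,\rmI_{2K}(t)},
\qquad \rmI_K(t):=\int_0^t\e^{Kr}\dd r,
\end{equation}
in which no linearization appears. For linear flows this last characterization goes back to Wang \cite{Wa}; see \cite{KS} for the nonsmooth case. The theorem covers finite dimension as well, and thus removes linearity from the corresponding equivalence in \cite{EKS}. We assume no local compactness, no non-branching property, and no strict convexity or differentiability of the energy.

The method comes from \cite[Sect.~11]{AES}. There the sum of the squared distance and the entropy is written as a supremum over Hamilton--Jacobi subsolutions and exponential integrals. The semigroup is moved onto the test functions by self-adjointness, and a Hopf--Cole transformation controls the exponential term. We have no self-adjointness, so we stay on the side of the test functions. With $Q_s$ the Hopf--Lax semigroup, the outcome is
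\begin{equation}\label{eq:introEVI}
\int\exp\Big(\frac{Q_1\phi-Q_A\sfP_tw}{t}\Big)\dd\m\le\int\exp\Big(\frac{\phi-w}{t}\Big)\dd\m,
\qquad A=\frac{\rmI_{2K}(t)}t .
\end{equation}
For a linear flow this is a dual form of the integrated EVI of \cite{AES}. To find a good midpoint of two measures, we test \eqref{eq:introEVI} against the first measure with $w$ and against the second with $-w$. Since $\sfP_t(-w)=-\sfP_tw$, the heat flow cancels, and the minimax theorem produces the midpoint. In this step linearity is replaced by the fact that $\sfP_t$ is odd.

Section~\ref{sec:prel} collects the known results that we use. Section~\ref{sec:BE} introduces the nonlinear Bakry--\'Emery condition and states the theorem.

In Section~\ref{sec:harnack} we derive Harnack inequalities from the gradient estimate. The usual interpolation along the semigroup cannot be differentiated, because the Laplacian may be multivalued and $\sfP^f_t$ need not be additive. A splitting scheme replaces this differentiation.

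Section~\ref{sec:convex} contains the duality argument described above. Together with Section~\ref{sec:harnack} it proves that the gradient estimate implies convexity.

Section~\ref{sec:back} shows that the criterion is necessary. The main step is a commutation inequality between $\sfP_t$ and $Q_s$. For linear flows this is the dual form of Wasserstein contraction \cite{Ku,BGL}; here we prove it by doubling the variables in the space of measures. Section~\ref{sec:ex} discusses examples.

Two limitations should be mentioned. As in \cite{AES}, the reference measure is a probability, and infinite measures are not treated. For $N<\infty$ the condition we characterize is the entropic one, $\CD^e(K,N)$. On essentially non-branching spaces, and for $N>1$, it coincides with $\CD(K,N)$ by \cite[Thm.~3.12]{EKS} and \cite{CM}.

\section{Preliminaries}\label{sec:prel}

In the whole paper $(X,\sfd)$ is a complete separable metric space and $\m$ is a Borel probability measure with full support. We write $L^p=L^p(X,\m)$, with norm $\|\cdot\|_p$, and $\Lb$ for the space of bounded Lipschitz functions. A class in $L^p$ is identified with its continuous representative when there is one. We fix $K\in\R$ and $N\in[1,\infty]$, with $1/\infty=0$.

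\subsection{Transport distance, entropy and duality}

Let $W$ be the quadratic Wasserstein distance on $\cP(X)$, possibly infinite, and let $\cP_2(X)$ be the set of measures with finite second moment. Put $\ent(\rho\m)=\int\rho\log\rho\dd\m$, and $\ent(\mu)=\infty$ if $\mu\not\ll\m$. The entropy is nonnegative and has weakly compact sublevels, and $W$ is weakly lower semicontinuous.

For $f\in L^\infty$ and $s>0$ set
\[
Q_sf(x):=\essinf_{y\in X}\Big(f(y)+\frac{\sfd^2(x,y)}{2s}\Big).
\]
For continuous $f$ this is the usual infimum. The function $Q_sf$ is bounded by $\|f\|_\infty$ and is Lipschitz, with a constant depending only on $s$ and $\|f\|_\infty$. If $f\in\Lb$ and $Q_0f:=f$, then $Q_sf(x)$ is Lipschitz in $(s,x)$, and by \cite[Sect.~3]{AGS1}
\begin{equation}\label{eq:HJ}
f-\frac s2\Lip(f)^2\le Q_sf\le f,\qquad \partial_sQ_sf+\frac12\wg{Q_sf}^2\le0\quad\text{a.e.},
\end{equation}
where $\wg{\,\cdot}$ is the weak gradient recalled below. The duality formulas of Kantorovich and Gibbs are
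\begin{align}
\frac1{2s}W^2(\mu,\nu)&=\sup_{\phi\in\Lb}\Big(\int Q_s\phi\dd\mu-\int\phi\dd\nu\Big),\label{eq:kant}\\
\log\int\e^f\dd\m&=\max_{\mu\in D(\ent)}\Big(\int f\dd\mu-\ent(\mu)\Big),\qquad f\in L^\infty.\label{eq:gibbs}
\end{align}

\begin{remark}[From measures to points]\label{rem:points}
Let $u,v\in L^2$ satisfy $\int u\dd\mu-\int v\dd\nu\le W^2(\mu,\nu)/(2s)+C$ for all probabilities $\mu,\nu$ with bounded densities and bounded supports. Estimating $W$ with the product coupling gives $u(x)-v(y)\le\sfd^2(x,y)/(2s)+C$ for $\m\otimes\m$-a.e.\ $(x,y)$. Recall also that a function with $u(x)-u(y)\le L\sfd(x,y)$ for a.e.\ $(x,y)$ has an $L$-Lipschitz representative.
\end{remark}

We use the minimax theorem in the following form, see e.g.\ \cite[Sect.~2]{LMS}.

\begin{theorem}[Minimax]\label{thm:minimax}
Let $\mathcal A$ be a convex subset of a Hausdorff locally convex space and let $\mathcal B$ be a convex subset of a vector space. Let $\mathcal L:\mathcal A\times\mathcal B\to\R$ be convex and lower semicontinuous in the first variable and concave in the second. If $\mathcal L(\cdot,b)$ has compact sublevels for some $b$, then $\min_{\mathcal A}\sup_{\mathcal B}\mathcal L=\sup_{\mathcal B}\inf_{\mathcal A}\mathcal L$.
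\end{theorem}

\subsection{Cheeger energy and heat flow}

Let $\lip f(x)=\limsup_{y\to x}|f(y)-f(x)|/\sfd(x,y)$, and define $\lip^+f$ in the same way with $(f(y)-f(x))^+$ in the numerator. The Cheeger energy is the $L^2$ relaxation of $f\mapsto\int(\lip f)^2\dd\m$. It has the form $\Ch(f)=\int\wg f^2\dd\m$, where $\wg f$ is the minimal weak upper gradient. Geodesics $\gamma$ are parametrized on $[0,1]$ with constant speed $\ell(\gamma)$. The following facts are proved in \cite[Sects.~4--6]{AGS1}.

\begin{proposition}[Calculus rules]\label{prop:calc}\
\begin{itemize}
\item[(a)] The map $f\mapsto\wg f$ is pointwise subadditive and absolutely homogeneous, is local, and obeys the chain rule. For $f\in\Lb$ one has $\wg f\le\lip^+f$ a.e.
\item[(b)] If $f_n\to f$ in $L^2$ and $\wg{f_n}\rightharpoonup G$ in $L^2$, then $f\in D(\Ch)$ and $\wg f\le G$.
\item[(c)] If $f\in D(\Ch)$ and $|f|\le M$, there are $f_n\in\Lb$ with $|f_n|\le M$ such that $f_n\to f$ and $\lip f_n\to\wg f$ in $L^2$.
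\item[(d)] Let $\Pi$ be a finite measure on geodesics, with $\int\ell^2\dd\Pi<\infty$ and with all time marginals bounded by $C\m$. For $f\in D(\Ch)$,
\[
\int|f(\gamma_1)-f(\gamma_0)|\dd\Pi\le\int\!\!\int_0^1\wg f(\gamma_r)\,\ell(\gamma)\dd r\dd\Pi .
\]
\end{itemize}
\end{proposition}

By (a) and (b), for bounded $\zeta\ge0$ the functional $f\mapsto\int\zeta\wg f\dd\m$ is convex and lower semicontinuous on the sublevels of $\Ch$. Hence weak gradients depend measurably on parameters, and Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\Big|\mathrm D\int_a^bf_s\dd s\Big|_w\le\int_a^b\wg{f_s}\dd s
\end{equation}
for continuous curves in $L^2$ with bounded energy. By Mazur's lemma, (b) also holds for time-dependent functions, with both convergences in $L^2((a,b)\times X)$.

We denote by $\Lap u:=-\partial(\frac12\Ch)(u)\subset L^2$ the possibly multivalued Laplacian. The heat flow $\sfP$ is the gradient flow of $\frac12\Ch$ in $L^2$ \cite{Br}. Its right derivative $\Delta\sfP_tf$ belongs to $\Lap\sfP_tf$ for $t>0$, and $\|\Delta\sfP_tf\|_2\le\|f\|_2/t$. For $f\in D(\Ch)$ one has the energy identity $2\int_0^t\|\Delta\sfP_rf\|_2^2\dd r=\Ch(f)-\Ch(\sfP_tf)$. The symmetries of $\Ch$ and \cite[Thm.~4.16]{AGS1} give
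\begin{equation}\label{eq:contr}
\sfP_t(\alpha f+\beta)=\alpha\sfP_tf+\beta,\qquad
\|\sfP_tf-\sfP_tg\|_p\le\|f-g\|_p
\end{equation}
for $\alpha,\beta\in\R$ and $p\in[1,\infty]$. Since $\sfP_t$ preserves order, the last inequality also holds for the positive parts of the two differences.

For integration by parts we use the cotangent module of \cite{Gi}. It carries a linear differential $d$, with $|df|=\wg f$, which obeys the Leibniz and chain rules. Its Banach dual is isometric, through integration, to the module of $L^2$ vector fields.

\begin{lemma}[Integration by parts]\label{lem:ibp}
If $\xi\in\Lap u$, there is a vector field $\mathbf b$ such that
\[
|\mathbf b|=\wg u,\qquad du(\mathbf b)=\wg u^2,\qquad \int dv(\mathbf b)\dd\m=-\int\xi v\dd\m\quad\forall v\in D(\Ch).
\]
Conversely, if $u\in D(\Ch)$, $\xi\in L^2$ and such a field exists, then $\xi\in\Lap u$.
\end{lemma}

\begin{proof}
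Test the subdifferential inequality with $u+\delta v$ and with $(1+\delta)u$, and let $\delta\to0^\pm$. This gives $|\int\xi v\dd\m|^2\le\Ch(u)\Ch(v)$ and $-\int\xi u\dd\m=\Ch(u)$. By the Hahn--Banach theorem, the functional $dv\mapsto-\int\xi v\dd\m$ is represented by a field with $\int|\mathbf b|^2\dd\m\le\Ch(u)$. Then
\[
\Ch(u)=\int du(\mathbf b)\dd\m\le\int\wg u\,|\mathbf b|\dd\m\le\Ch(u),
\]
which forces the two pointwise identities. The converse follows by integrating $d(v-u)(\mathbf b)\le\frac12\wg v^2-\frac12\wg u^2$.
\end{proof}

The space has the \emph{Sobolev-to-Lipschitz property} if every $f\in D(\Ch)$ with $\wg f\le1$ has a $1$-Lipschitz representative. In this case $X$ is a length space, by the following argument from \cite{AGS3}. If $2r>\sfd(x,y)$ and the open balls of radius $r$ around $x$ and $y$ were disjoint, the function $(r-\sfd(\cdot,x))^+-(r-\sfd(\cdot,y))^+$ would violate the property. So approximate midpoints exist.

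\subsection{The curvature-dimension condition}

\begin{definition}[Entropic curvature-dimension condition]\label{def:CD}
The space satisfies $\CD^e(K,N)$ if for all $\mu_0,\mu_1\in\cP_2(X)\cap D(\ent)$ there are a $W$-geodesic $(\mu_r)$ joining them and a solution $E\in C^2([0,1])$ of
\begin{equation}\label{eq:ode}
E''=KW^2(\mu_0,\mu_1)+\frac{(E')^2}N,\qquad E(0)=\ent(\mu_0),\quad E(1)=\ent(\mu_1),
\end{equation}
such that $\ent(\mu_r)\le E(r)$ for all $r\in[0,1]$.
\end{definition}

For $N=\infty$ this is $\CD(K,\infty)$, and for every $N$ it implies $\CD(K,\infty)$. For $N<\infty$, write $D=W(\mu_0,\mu_1)$. The substitution $U=\e^{-E/N}$ turns the equation into $U''=-KD^2U/N$, so we recover the definition of \cite{EKS}. Problem \eqref{eq:ode} is then solvable exactly when $KD^2<N\pi^2$, the solution is unique, and
\begin{equation}\label{eq:mid}
U(\tfrac12)=\frac{U(0)+U(1)}{2\cos\big(\frac D2\sqrt{K/N}\big)},
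\end{equation}
with the hyperbolic cosine of $\frac D2\sqrt{-K/N}$ when $K<0$.

The condition extends to all $\mu_0,\mu_1\in D(\ent)$ at finite distance. If $K>0$ and $N<\infty$, then $X$ is bounded and there is nothing to prove. Otherwise restrict an optimal plan to an increasing sequence of bounded sets and normalize. The distances and entropies of the marginals converge, hence so do the solutions of \eqref{eq:ode}. The corresponding geodesics are equi-Lipschitz and lie in a sublevel of $\ent$. A subsequence therefore converges weakly at every time to a geodesic with the required bound.

Every $W$-geodesic is the family of time marginals of a measure $\Pi$ on geodesics whose endpoints are optimally coupled; see \cite{Li} and \cite[Sect.~5]{AES}. We also need a theorem of Rajala \cite[Thm.~1.3]{Ra}, for which see also \cite[Sect.~4]{AGMR}.

\begin{theorem}[Geodesics with bounded density]\label{thm:rajala}
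Assume $\CD(K,\infty)$. Let $\mu_0,\mu_1\le C\m$ be probabilities concentrated on a set of diameter $R<\infty$. Then they are joined by a geodesic with $\mu_r\le C\e^{K^-R^2/12}\m$ for all $r$.
\end{theorem}

\section{The Bakry--\'Emery condition for a nonlinear heat flow}\label{sec:BE}

For $f\in L^2$ and $g\in L^\infty$, the quotients $(\sfP_t(f+hg)-\sfP_tf)/h$ are bounded by $\|g\|_\infty$, because of \eqref{eq:contr}. We call each of their weak$^*$ limit points as $h\downarrow0$ a \emph{linearization} and denote it by $\sfP_t^fg$. If $\sfP_t$ is linear, the only linearization is $\sfP_tg$.

For $N<\infty$, an \emph{$N$-weight} is a continuous function $c:(0,\infty)\to(0,\infty)$ with $c(t)/t\to2/N$ as $t\downarrow0$. The only $\infty$-weight is $c\equiv0$.

\begin{definition}[Bakry--\'Emery condition]\label{def:BE}
The space satisfies $\BE(K,N)$ if there is an $N$-weight $c$ with the following property. For every $f\in\Lb$ and a.e.\ $t>0$, at least one linearization satisfies
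\begin{equation}\label{eq:BE}
\e^{2Kt}\wg{\sfP_tf}^2+c(t)\,(\Delta\sfP_tf)^2\le\sfP_t^f\big(\wg f^2\big)\qquad\m\text{-a.e.}
\end{equation}
\end{definition}

For linear flows this is the estimate of Bakry and Ledoux \cite{BL}, in the form used in \cite{EKS}.

To state the dimensional versions of \eqref{eq:logH} and \eqref{eq:introEVI}, fix an $N$-weight $c$. Let $\eps>0$, and let $\theta\in C^1([0,1])$ be positive on $[0,1)$ with $\theta(1)=0$. Set
\begin{equation}\label{eq:AB}
t:=\theta(0),\qquad A:=\int_0^1\e^{2K\theta}\dd s,\qquad B:=\int_0^1\frac{(\theta'+\eps)^2}{2c(\theta)}\dd s .
\end{equation}
We call $(\eps,\theta)$ \emph{admissible} if $B<\infty$. For $N=\infty$ this means by convention that $\theta(s)=\eps(1-s)$, and the last integrand is read as $0$. Finally, we write
\[
V_\eps w:=-2\eps\log\sfP_\eps\big(\e^{-w/(2\eps)}\big)
\]
for the Hopf--Cole transform of the heat flow.

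\begin{theorem}[Equivalence of the curvature conditions]\label{thm:main}
For $K\in\R$ and $N\in[1,\infty]$ the following are equivalent.
\begin{itemize}
\item[(i)] The space has the Sobolev-to-Lipschitz property and satisfies $\BE(K,N)$.
\item[(ii)] $X$ is a length space and, for some $N$-weight, all admissible $(\eps,\theta)$ and all $w\in\Lb$,
\begin{equation}\label{eq:harnack}
V_\eps w\le Q_A\sfP_tw+B\qquad\m\text{-a.e.}
\end{equation}
\item[(iii)] $X$ is a length space and, for some $N$-weight, all admissible $(\eps,\theta)$ and all $\phi,w\in\Lb$,
\begin{equation}\label{eq:dualEVI}
\int\exp\Big(\frac{Q_1\phi-Q_A\sfP_tw-B}\eps\Big)\dd\m\le\int\exp\Big(\frac{\phi-w}\eps\Big)\dd\m .
\end{equation}
\item[(iv)] The space satisfies $\CD^e(K,N)$.
\end{itemize}
In this case \eqref{eq:BE} holds for every linearization, with $c(t)=2t^2/(N\,\rmI_{-2K}(t))$.
\end{theorem}

For $N=\infty$ we have $\eps=t$, $A=\rmI_{2K}(t)/t$ and $B=0$. The substitution $w=-2t\log f$ then shows that \eqref{eq:harnack} is exactly \eqref{eq:logH}, for a.e.\ $(x,y)$ and for all $f\in\Lb$ with $\inf f>0$.

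We prove (i)$\Rightarrow$(ii) in Section~\ref{sec:harnack}, (ii)$\Rightarrow$(iii)$\Rightarrow$(iv) in Section~\ref{sec:convex}, and (iv)$\Rightarrow$(i), with the last assertion, in Section~\ref{sec:back}.

\section{From the gradient estimate to Harnack inequalities}\label{sec:harnack}

In this section we assume (i). We have seen that $X$ is then a length space. The right-hand side of \eqref{eq:BE} is at most $\Lip(f)^2$, so the Sobolev-to-Lipschitz property gives
\begin{equation}\label{eq:lip}
\Lip(\sfP_tf)\le\e^{-Kt}\Lip(f),\qquad f\in\Lb,
\end{equation}
first for a.e.\ $t$ and then, by continuity in $L^2$, for all $t$. It remains to prove the following.

\begin{proposition}[Harnack inequality]\label{prop:harnack}
Inequality \eqref{eq:harnack} holds with the weight of Definition~\ref{def:BE}.
\end{proposition}

We first describe the formal computation. The curve $w_s=-2\eps\log\sfP_{\eps s}(\e^{-w/(2\eps)})$ solves $\partial_sw_s+\frac12\wg{w_s}^2=\eps\Delta w_s$. If $\sfP_t$ were differentiable, $\chi_s=\sfP_{\theta(s)}w_s$ would satisfy
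\[
\partial_s\chi_s=(\theta'+\eps)\Delta\chi_s-\frac12\sfP^{w_s}_{\theta}\big(\wg{w_s}^2\big)
\le\frac{(\theta'+\eps)^2}{2c(\theta)}-\frac{\e^{2K\theta}}2\wg{\chi_s}^2 .
\]
So $\chi$ would be a Hamilton--Jacobi subsolution joining $\sfP_tw$ to $V_\eps w$. To prove this inequality we let the diffusion and the gradient term act alternately. Three lemmas are needed.

\begin{lemma}[Weak subsolutions are metric subsolutions]\label{lem:sub}
Let $\phi_s$, $s\in[0,S]$, be uniformly bounded and uniformly Lipschitz functions which form an absolutely continuous curve in $L^2$. Suppose that $\partial_s\phi_s+\frac12\vartheta(s)\wg{\phi_s}^2\le0$ a.e., where $\vartheta$ is continuous and positive. Then, with $\Theta=\int_0^S\vartheta\dd s$,
\[
\phi_S(y)-\phi_0(x)\le\frac{\sfd^2(x,y)}{2\Theta}\qquad\text{for all }x,y\in X .
\]
\end{lemma}

\begin{proof}
Since $\m$ has full support, $\phi$ is jointly continuous. Fix $a>\sfd(x,y)/\Theta$ and put $\psi_s=\phi_s-\frac{a^2}2\int_0^s\vartheta$. Young's inequality gives $\partial_s\psi_s+a\vartheta\wg{\psi_s}\le0$. In particular $s\mapsto\psi_s(z)$ is nonincreasing for every $z$.

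Suppose that $\psi_S(y)>\psi_0(x)$. Choose a smooth nondecreasing $\eta:\R\to[0,1]$ with $\eta(\psi_0(x))=0$ and $\eta(\psi_S(y))=1$. The continuous function $T=\int_0^S\vartheta(s)\eta(\psi_s)\dd s$ satisfies $T(x)=0$ and $T(y)=\Theta$. By \eqref{eq:jensen},
\[
\wg T\le\int_0^S\vartheta\,\eta'(\psi_s)\wg{\psi_s}\dd s\le\frac{\eta(\psi_0)-\eta(\psi_S)}a\le\frac1a .
\]
The Sobolev-to-Lipschitz property yields $\Theta\le\sfd(x,y)/a$, a contradiction. Hence $\phi_S(y)-\phi_0(x)\le a^2\Theta/2$, and we let $a\downarrow\sfd(x,y)/\Theta$.
\end{proof}

\begin{lemma}[The gradient estimate along segments]\label{lem:segment}
Let $f,F\in\Lb$, $f_r=f-rF$ and $U(r,t)=\sfP_tf_r$. At a.e.\ $(r,t)\in\R\times(0,\infty)$ the $L^2$-valued map $U$ is differentiable and
\[
\Big\|\Big(\partial_rU+\frac{\e^{2Kt}}2\wg U^2+\frac{c(t)}2(\partial_tU)^2\Big)^+\Big\|_1\le\Big\|\frac12\wg{f_r}^2-F\Big\|_1 .
\]
\end{lemma}

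\begin{proof}
The map $U$ is locally Lipschitz with values in a Hilbert space, so it is differentiable a.e. At a point of differentiability $\partial_tU=\Delta\sfP_tf_r$, and $(\sfP_t(f_r+2hF)-\sfP_tf_r)/h\to-2\partial_rU$ in $L^2$. By \eqref{eq:contr} with $p=1$, every linearization then satisfies
\[
\big\|\sfP_t^{f_r}(\wg{f_r}^2)+2\partial_rU\big\|_1\le\big\|\wg{f_r}^2-2F\big\|_1 .
\]
For each $r$, \eqref{eq:BE} applies to $f_r$ for a.e.\ $t$. Both sides of the asserted inequality are measurable in $(r,t)$, so Fubini's theorem concludes the proof.
\end{proof}

The third lemma is a product formula of Trotter type (compare \cite{KM}) in which the gradients converge as well. Fix $\eps>0$ and $w_0\in\Lb$. Let $h=2^{-j}$, and let $F:[0,1)\to\Lb$ take a constant value $F_{(k)}$ on each interval $[kh,(k+1)h)$. The associated \emph{splitting curve} $\hat w$ is defined by
\begin{equation}\label{eq:split}
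f_0=w_0,\qquad f_{k+1}=\sfP_{\eps h}(f_k-hF_{(k)}),\qquad \hat w_{kh+r}=f_k-rF_{(k)}\quad(0\le r<h).
\end{equation}
By \eqref{eq:lip} it takes values in $\Lb$.

\begin{lemma}[Splitting]\label{lem:split}
Let $w\in W^{1,2}(0,1;L^2)$ and $G\in L^2((0,1)\times X)$ satisfy $w_0\in\Lb$ and $\dot w_s+G_s\in\eps\Lap w_s$ for a.e.\ $s$. There are $h_n\to0$ and step functions $F^n$ as above whose splitting curves $w^n$ satisfy $\sup_{s<1}\|w^n_s-w_s\|_2\to0$ and
\[
F^n\to G,\qquad \wg{w^n}\to\wg w\qquad\text{in }L^2((0,1)\times X).
\]
\end{lemma}

\begin{proof}
Fix a dyadic step function $F$ with values in $\Lb$, and let $h=2^{-j}$ be small. The constants in $O(\cdot)$ may depend on $F$ but not on $h$. For $s=kh+r$ with $0\le r<h$, put
\[
y_s=\sfP_{\eps r}(f_k-hF_{(k)}),\qquad z_s=y_s+(h-r)F_{(k)} .
\]
The curve $z$ extends continuously to $[0,1]$, $z_0=w_0$, and $\dot z+F=\dot y\in\eps\Lap y$ a.e.

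The seminorm $\Ch^{1/2}$ does not increase along the heat flow and increases by $O(h)$ along each segment in \eqref{eq:split}. So all the energies are $O(1)$, and summing the energy identities gives $\int_0^1\|\dot y\|_2^2\dd s=O(1)$. Since $z_s-\hat w_s=y_s-y_{kh}$, we obtain, uniformly in $s$,
\[
\|z_s-y_s\|_2=O(h),\qquad\|z_s-\hat w_s\|_2=O(\sqrt h).
\]
Monotonicity of the subdifferential gives $\langle\dot y-\dot w-G,y-w\rangle\le0$, where $\langle\cdot,\cdot\rangle$ is the scalar product of $L^2$. Therefore
\[
\frac{\mathrm d}{\mathrm ds}\frac12\|z-w\|_2^2\le O(h)\|\dot y-\dot w-G\|_2+\|F-G\|_2\|z-w\|_2,
\]
and integration yields
\begin{equation}\label{eq:s1}
\sup_s\|z_s-w_s\|_2\le2\|F-G\|_{L^2((0,1)\times X)}+O(\sqrt h).
\end{equation}
For $s=kh+r$ with $k\ge1$ we have $\Ch(\hat w_s)\le\Ch(f_k)+O(h)\le\Ch(y_{s-h})+O(h)$. Moreover $\eps\Ch(y)=-\langle\dot y,y\rangle$ by Lemma~\ref{lem:ibp}. It follows that
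\begin{equation}\label{eq:s2}
\eps\int_0^1\Ch(\hat w_s)\dd s\le\frac12\|w_0\|_2^2-\frac12\|z_1\|_2^2-\int_0^1\langle F,z\rangle\dd s+O(h).
\end{equation}
Choose $F^n\to G$, and then $h_n$ so small that all the error terms tend to zero. By \eqref{eq:s1} the curves $w^n$ converge uniformly to $w$, and the right-hand side of \eqref{eq:s2} tends to
\[
-\int_0^1\langle\dot w+G,w\rangle\dd s=\eps\int_0^1\Ch(w_s)\dd s .
\]
Thus the upper limit of the $L^2$ norms of $\wg{w^n}$ is at most the norm of $\wg w$. Every weak limit point of $\wg{w^n}$ dominates $\wg w$, by Proposition~\ref{prop:calc}(b). These two facts imply strong convergence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:harnack}]
\textbf{Step 1: the Hopf--Cole transformation.}
Put $u_s=\sfP_{\eps s}(\e^{-w/(2\eps)})$ and $w_s=-2\eps\log u_s$, so that $w_0=w$ and $w_1=V_\eps w$. The functions $u_s$ are uniformly bounded, bounded away from zero, and uniformly Lipschitz by \eqref{eq:lip}. Both curves belong to $W^{1,2}(0,1;L^2)$.

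For a.e.\ $s$, let $\mathbf b$ be the field given by Lemma~\ref{lem:ibp} for $\dot u_s/\eps\in\Lap u_s$, and put $\tilde{\mathbf b}=-2\eps\mathbf b/u_s$. Then $|\tilde{\mathbf b}|=\wg{w_s}$ and $dw_s(\tilde{\mathbf b})=\wg{w_s}^2$. For $v\in D(\Ch)$,
\[
\int dv(\tilde{\mathbf b})\dd\m=-2\eps\int\Big(d\Big(\frac v{u_s}\Big)(\mathbf b)+v\frac{\wg{u_s}^2}{u_s^2}\Big)\dd\m
=-\frac1\eps\int v\Big(\dot w_s+\frac12\wg{w_s}^2\Big)\dd\m .
\]
By the converse part of Lemma~\ref{lem:ibp}, Lemma~\ref{lem:split} applies with $G_s=\frac12\wg{w_s}^2$. The resulting curves satisfy
\begin{equation}\label{eq:err}
\varrho_n:=\int_0^1\Big\|\frac12\wg{w^n_s}^2-F^n_s\Big\|_1\dd s\longrightarrow0 .
\end{equation}

\textbf{Step 2: approximate subsolutions.}
For $s=kh_n+r$ with $0\le r<h_n$, set
\[
\theta_n(s)=\theta(s)+\eps r+\delta_n,\qquad\chi^n_s=\sfP_{\theta_n(s)}w^n_s .
\]
By Fubini's theorem we can choose $\delta_n\in(0,1/n)$ so that, on each of the finitely many segments, the conclusion of Lemma~\ref{lem:segment} holds at $(r,\theta_n(s))$ for a.e.\ $r$.

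At a grid point $s=(k+1)h_n$ the jumps of $\theta_n$ and $w^n$ cancel, because
\[
\sfP_{\theta(s)+\eps h_n+\delta_n}(f_k-h_nF^n_{(k)})=\sfP_{\theta(s)+\delta_n}f_{k+1}.
\]
So $\chi^n$ is a Lipschitz curve in $L^2$. On each segment $\partial_s\chi^n=\partial_rU+(\theta'+\eps)\partial_tU$ a.e. Young's inequality and Lemma~\ref{lem:segment} give
\begin{equation}\label{eq:approx}
\int_0^1\Big\|\Big(\partial_s\chi^n_s+\frac{\e^{2K\theta_n}}2\wg{\chi^n_s}^2-\frac{(\theta'+\eps)^2}{2c(\theta_n)}\Big)^+\Big\|_1\dd s\le\varrho_n .
\end{equation}

\textbf{Step 3: passage to the limit.}
Fix $S<1$. On $[0,S]$ the curves $\chi^n$ converge uniformly in $L^2$ to $\chi_s=\sfP_{\theta(s)}w_s$, which is absolutely continuous in $L^2$ on this interval. Integrating the expression in \eqref{eq:approx} over $(0,S)\times X$ shows that $\wg{\chi^n}$ is bounded in $L^2((0,S)\times X)$. Now multiply the same expression by a bounded function $\zeta\ge0$ on $X$ and integrate over $(a,b)\times X$, where $0\le a<b\le S$. By \eqref{eq:err} and Proposition~\ref{prop:calc}(b) we can pass to the limit. Since $a,b,\zeta$ are arbitrary,
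\[
\partial_s\chi_s+\frac{\e^{2K\theta}}2\wg{\chi_s}^2\le\frac{(\theta'+\eps)^2}{2c(\theta)}\qquad\text{a.e.\ in }(0,S)\times X .
\]
The functions $\chi_s$ are uniformly bounded and uniformly Lipschitz. Subtract the primitive of the right-hand side, apply Lemma~\ref{lem:sub}, and let $S\uparrow1$. We obtain
\[
V_\eps w(y)-\sfP_tw(x)\le\frac{\sfd^2(x,y)}{2A}+B\qquad\text{for all }x,y\in X,
\]
which is \eqref{eq:harnack}.
\end{proof}

\section{From Harnack inequalities to convexity of the entropy}\label{sec:convex}

\subsection{The dual evolution variational inequality}

The next lemma needs no curvature assumption. It plays the role of the conservation of mass in \cite[Sect.~11]{AES}. Its proof is the weighted $L^2$ estimate of Davies and Gaffney \cite{Da}, which does not depend on linearity.

\begin{lemma}[Monotonicity of the exponential integral]\label{lem:DG}
For $\phi,w\in\Lb$ and $\eps>0$,
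\[
\int\exp\Big(\frac{Q_1\phi-V_\eps w}\eps\Big)\dd\m\le\int\exp\Big(\frac{\phi-w}\eps\Big)\dd\m .
\]
\end{lemma}

\begin{proof}
Put $u_s=\sfP_{\eps s}(\e^{-w/(2\eps)})$ and $\phi_s=Q_s\phi$. The two sides are the values at $s=1$ and $s=0$ of the absolutely continuous function $s\mapsto\int u_s^2\e^{\phi_s/\eps}\dd\m$. Use \eqref{eq:HJ}, and Lemma~\ref{lem:ibp} with the test function $u_s\e^{\phi_s/\eps}$. They show that the derivative is at most
\[
\int\e^{\phi_s/\eps}\Big(-2\eps\wg{u_s}^2+2u_s\wg{u_s}\wg{\phi_s}-\frac{u_s^2}{2\eps}\wg{\phi_s}^2\Big)\dd\m\le0 .\qedhere
\]
\end{proof}

Inserting \eqref{eq:harnack} in this lemma gives \eqref{eq:dualEVI}. This proves (ii)$\Rightarrow$(iii).

\subsection{Construction of midpoints}

We now assume (iii). For an EVI flow, Daneri and Savar\'e \cite{DS} obtain convexity by letting an approximate midpoint evolve. The following proposition yields a measure with the same properties by duality.

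\begin{proposition}[Regularized midpoints]\label{prop:mid}
Let $\mu_0,\mu_1\in\cP_2(X)\cap D(\ent)$ and $D=W(\mu_0,\mu_1)$. For $i=0,1$ let $(\eps_i,\theta_i)$ be admissible, with constants $A_i,B_i$, and suppose that $\theta_0(0)=\theta_1(0)=t$. Then there is $\nu\in D(\ent)$ such that
\begin{equation}\label{eq:regmid}
\frac12\sum_{i=0}^1W^2(\mu_i,\nu)+(\eps_0+\eps_1)\ent(\nu)\le\sum_{i=0}^1\Big(\frac{D^2}{8A_i}+B_i+\eps_i\ent(\mu_i)\Big).
\end{equation}
\end{proposition}

\begin{proof}
Write $\bar\eps=\eps_0+\eps_1$. For $\nu\in D(\ent)$ and $\phi_0,\phi_1\in\Lb$ put
\[
\mathcal L(\nu;\phi_0,\phi_1)=\sum_i\Big(\int Q_1\phi_i\dd\mu_i-\int\phi_i\dd\nu\Big)+\bar\eps\ent(\nu).
\]
By \eqref{eq:kant}, its supremum over $(\phi_0,\phi_1)$ is the left-hand side of \eqref{eq:regmid}. By \eqref{eq:gibbs},
\begin{equation}\label{eq:inf}
\inf_\nu\mathcal L=\sum_i\int Q_1\phi_i\dd\mu_i-\bar\eps\Lambda,\qquad\Lambda:=\log\int\e^{(\phi_0+\phi_1)/\bar\eps}\dd\m .
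\end{equation}
The map $\phi\mapsto Q_1\phi$ is concave and $\mathcal L(\cdot\,;0,0)=\bar\eps\ent$ has weakly compact sublevels. By Theorem~\ref{thm:minimax}, it suffices to bound \eqref{eq:inf} by the right-hand side of \eqref{eq:regmid} for each pair $(\phi_0,\phi_1)$.

Choose
\[
w_0=\frac{\eps_1\phi_0-\eps_0\phi_1}{\bar\eps},\qquad w_1=-w_0,\qquad\text{so that}\qquad\frac{\phi_i-w_i}{\eps_i}=\frac{\phi_0+\phi_1}{\bar\eps}.
\]
Then \eqref{eq:dualEVI} and \eqref{eq:gibbs} give
\begin{equation}\label{eq:each}
\int Q_1\phi_i\dd\mu_i-\eps_i\Lambda\le\int Q_{A_i}\sfP_tw_i\dd\mu_i+B_i+\eps_i\ent(\mu_i).
\end{equation}
Now $\sfP_tw_0+\sfP_tw_1=0$ by \eqref{eq:contr}. Hence, for all $x_0,x_1\in X$,
\[
\sum_iQ_{A_i}\sfP_tw_i(x_i)\le\essinf_{z\in X}\sum_i\frac{\sfd^2(x_i,z)}{2A_i}\le\sum_i\frac{\sfd^2(x_0,x_1)}{8A_i}.
\]
The last step uses approximate midpoints and the full support of $\m$. Integrate this inequality against an optimal coupling of $\mu_0$ and $\mu_1$, and insert the result in the sum of the two inequalities \eqref{eq:each}.
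\end{proof}

\begin{proof}[Proof of {\rm(iii)}$\Rightarrow${\rm(iv)}]
Let $\mu_0,\mu_1$ and $D$ be as above.

\textbf{Step 1: midpoints.}
Assume that \eqref{eq:ode} has a solution $E$. We claim that $\mu_0$ and $\mu_1$ have a midpoint $\nu$ with $\ent(\nu)\le E(\frac12)$.

The functions $E_0(s)=E(\frac{1-s}2)$ and $E_1(s)=E(\frac{1+s}2)$ satisfy
\[
E_i''=\frac{KD^2}4+\frac{(E_i')^2}N,\qquad E_i(0)=E(\tfrac12),\qquad E_i(1)=\ent(\mu_i),\qquad E_0'(0)+E_1'(0)=0 .
\]
Define
\[
\theta_i(s)=\eps_i\int_s^1\exp\Big(\frac2N\big(E_i(r)-E_i(s)\big)\Big)\dd r,
\]
with $\eps_i>0$ chosen so that $\theta_i(0)=1$. Then $\theta_i'+\eps_i=-2\theta_iE_i'/N$. For every $\delta>0$ the pair $(\delta\eps_i,\delta\theta_i)$ is admissible. Since $c(t)/t\to2/N$, its constants satisfy, as $\delta\downarrow0$,
\[
\frac{D^2}{8A_i}+B_i=\frac{D^2}8+\delta\int_0^1\theta_i\Big(\frac{(E_i')^2}N-\frac{KD^2}4\Big)\dd s+o(\delta).
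\]
By the equations for $E_i$ and $\theta_i$, the integrand equals $-(\theta_iE_i')'-\eps_iE_i'$. The integral is therefore $E_i'(0)+\eps_i\big(E(\frac12)-\ent(\mu_i)\big)$. Proposition~\ref{prop:mid} gives measures $\nu_\delta$ with
\[
\frac12\sum_iW^2(\mu_i,\nu_\delta)+\delta\bar\eps\ent(\nu_\delta)\le\frac{D^2}4+\delta\bar\eps E(\tfrac12)+o(\delta),\qquad\bar\eps=\eps_0+\eps_1 .
\]
The first term is at least $D^2/4$, so $\ent(\nu_\delta)\le E(\frac12)+o(1)$. Any weak limit point $\nu$ satisfies $\ent(\nu)\le E(\frac12)$ and $\sum_iW^2(\mu_i,\nu)\le D^2/2$. The latter inequality forces $W(\mu_i,\nu)=D/2$, which proves the claim.

\textbf{Step 2: solvability of \eqref{eq:ode}.}
This is only an issue when $K>0$ and $N<\infty$. Suppose that $KD^2\ge N\pi^2$. The distance from $\mu_0$ to $(1-r)\mu_0+r\mu_1$ is continuous in $r$, and these measures have bounded entropy. We can therefore apply Step~1 to pairs of bounded entropy whose distance increases to $\pi\sqrt{N/K}$. By \eqref{eq:mid}, the entropy of their midpoints tends to $-\infty$. This contradicts $\ent\ge0$.

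\textbf{Step 3: geodesics.}
Apply Step~1 repeatedly to define $\mu_r$ for dyadic $r$, with $W(\mu_r,\mu_{r'})=|r-r'|D$. The restriction of $E$ to a dyadic interval of length $2^{-k}$, reparametrized on $[0,1]$, solves the equation in \eqref{eq:ode} with distance $2^{-k}D$. The midpoint value of a solution is nondecreasing in its boundary values; for $N<\infty$ this is \eqref{eq:mid}. By induction, $\ent(\mu_r)\le E(r)$ for all dyadic $r$. Completeness of $\cP_2(X)$ and lower semicontinuity of $\ent$ extend the curve and the bound to $[0,1]$.
\end{proof}

\section{Necessity of the gradient estimate}\label{sec:back}

In this section we assume $\CD^e(K,N)$. The Sobolev-to-Lipschitz property is a known consequence. Indeed, let $\wg f\le1$, and let $\mu,\nu$ have bounded densities and supports. Theorem~\ref{thm:rajala} and Proposition~\ref{prop:calc}(d) give
\[
\int f\dd(\mu-\nu)\le W(\mu,\nu)\le\frac{W^2(\mu,\nu)}{2s}+\frac s2\qquad\text{for all }s>0 .
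\]
Now use Remark~\ref{rem:points} and optimize over rational $s$.

\subsection{Commutation with the Hopf--Lax semigroup}

For $a,b>0$ we use the quantities
\[
\tau=\frac23\big(a+\sqrt{ab}+b\big),\qquad\kappa=N\big(\sqrt a-\sqrt b\big)^2,
\]
which appear in the Wasserstein estimates of \cite{EKS}. If $N=\infty$ we only allow $a=b$, and we set $\kappa=0$.

The next lemma is a version of the doubling of variables of \cite{CIL}. Points are replaced by measures and the entropy serves as a penalization, as in the comparison arguments of \cite{FK}. Related estimates for linear Laplacians appear in \cite{MS}.

\begin{lemma}[Two-point inequality]\label{lem:two}
Let $u,v\in D(\Ch)$ with $|u|,|v|\le M$, and let $\lambda,\eps>0$. The functional
\[
J(\mu,\nu)=\int u\dd\mu-\int v\dd\nu-\frac\lambda2W^2(\mu,\nu)-\eps\ent(\mu)-\eps\ent(\nu)
\]
has a maximizer in $D(\ent)^2$ such that $\mu,\nu\le\e^{4M/\eps}\m$, $\lambda W^2(\mu,\nu)\le4M$, and
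\begin{equation}\label{eq:two}
a\int\xi\dd\mu-b\int\eta\dd\nu\le\lambda\Big(\kappa-\frac{K\tau}2W^2(\mu,\nu)\Big)\qquad\text{for all }\xi\in\Lap u,\ \eta\in\Lap v .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: the dual problem.}
We minimize
\[
S(\phi,\psi)=\int\e^{(u-\phi)/\eps}\dd\m+\int\e^{(\psi-v)/\eps}\dd\m
\]
over the convex set of pairs in $\Lb$ with $\phi(x)-\psi(y)\le\frac\lambda2\sfd^2(x,y)$. Note that such pairs satisfy $\phi\le\psi$.

Truncating both functions from above at $M$ preserves the constraint. It raises the first integrand by at most $(\phi-M)^+/\eps$ and lowers the second by at least $(\psi-M)^+/\eps$, so it does not increase $S$. The same is true of truncation from below at $-M$. Next, replacing $\phi$ by $Q_{1/\lambda}\psi$, and then $\psi$ by $-Q_{1/\lambda}(-\phi)$, does not increase $S$ either. We may thus restrict to functions bounded by $M$ whose Lipschitz constants are bounded in terms of $M$ and $\lambda$. This class is sequentially compact for pointwise convergence, so it contains a minimizer $(\phi,\psi)$.

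Adding the same constant to $\phi$ and $\psi$ shows that the two integrals in $S$ have a common value $Z$. Put
\[
\mu=Z^{-1}\e^{(u-\phi)/\eps}\m,\qquad\nu=Z^{-1}\e^{(\psi-v)/\eps}\m .
\]
The first-order condition says that $(\phi,\psi)$ maximizes $\int\tilde\phi\dd\mu-\int\tilde\psi\dd\nu$ among all pairs $(\tilde\phi,\tilde\psi)$ satisfying the constraint. By \eqref{eq:kant},
\begin{equation}\label{eq:pot}
\int\phi\dd\mu-\int\psi\dd\nu=\frac\lambda2W^2(\mu,\nu).
\end{equation}
Hence $J(\mu,\nu)=2\eps\log Z$, while $J\le2\eps\log Z$ everywhere by the constraint and \eqref{eq:gibbs}. So $(\mu,\nu)$ is a maximizer, and it obeys the stated bounds on the densities and on $W$.

\textbf{Step 2: Lipschitz data.}
Suppose that $u,v\in\Lb$. Let $(\mu_r)$ and $E$ be given by $\CD^e(K,N)$ for $\mu_0=\mu$ and $\mu_1=\nu$, and let $\Pi$ be a lifting of $(\mu_r)$. By \eqref{eq:pot}, for $\Pi$-a.e.\ $\gamma$ the constraint is an equality at $(\gamma_0,\gamma_1)$. Therefore
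\[
\phi(z)-\phi(\gamma_0)\le\frac\lambda2\big(\sfd^2(z,\gamma_1)-\ell^2\big)\qquad\text{for all }z\in X,
\]
where $\ell=\ell(\gamma)$. This implies $\lip^+\phi(\gamma_0)\le\lambda\ell$ and $\phi(\gamma_0)-\phi(\gamma_r)\ge\lambda(r-r^2/2)\ell^2$. By \eqref{eq:gibbs},
\[
\eps\big(E(r)-E(0)\big)\ge\eps\big(\ent(\mu_r)-\ent(\mu)\big)\ge\int(u-\phi)\dd(\mu_r-\mu).
\]
Divide by $r$ and let $r\downarrow0$. Fatou's lemma, Young's inequality and Proposition~\ref{prop:calc}(a) give
\[
\eps E'(0)\ge\int\big(\lambda\ell^2-\ell\lip u(\gamma_0)\big)\dd\Pi\ge\frac1{2\lambda}\int\big(\wg\phi^2-(\lip u)^2\big)\dd\mu .
\]
The same argument at the other endpoint gives
\[
-\eps E'(1)\ge\frac1{2\lambda}\int\big(\wg\psi^2-(\lip v)^2\big)\dd\nu .
\]
Let $\omega(r)=(1-r)\sqrt a+r\sqrt b$, so that $\int_0^1\omega^2\dd r=\tau/2$. By \eqref{eq:ode} and Young's inequality,
\[
aE'(0)-bE'(1)=-\int_0^1\Big(2\omega\omega'E'+\frac{\omega^2(E')^2}N+K\omega^2W^2(\mu,\nu)\Big)\dd r\le\kappa-\frac{K\tau}2W^2(\mu,\nu).
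\]
We have proved that
\begin{equation}\label{eq:two2}
\frac a{2\eps}\int\big(\wg\phi^2-G_u^2\big)\dd\mu+\frac b{2\eps}\int\big(\wg\psi^2-G_v^2\big)\dd\nu\le\lambda\Big(\kappa-\frac{K\tau}2W^2(\mu,\nu)\Big)
\end{equation}
with $G_u=\lip u$ and $G_v=\lip v$.

\textbf{Step 3: general data.}
Approximate $u,v$ by $u_n,v_n$ as in Proposition~\ref{prop:calc}(c). Along a subsequence the data converge a.e., and the minimizers $(\phi_n,\psi_n)$ of Step~1 converge pointwise. By dominated convergence, their limit $(\phi,\psi)$ is a minimizer for $(u,v)$. The densities of $\mu_n,\nu_n$ converge boundedly a.e.\ to those of $\mu,\nu$, and $W(\mu_n,\nu_n)\to W(\mu,\nu)$ by \eqref{eq:pot}. Proposition~\ref{prop:calc}(b) now gives \eqref{eq:two2} with $G_u=\wg u$ and $G_v=\wg v$.

Finally, apply Lemma~\ref{lem:ibp} with the density of $\mu$ as test function:
\[
\int\xi\dd\mu=\frac1\eps\int\big(d\phi(\mathbf b)-\wg u^2\big)\dd\mu\le\frac1{2\eps}\int\big(\wg\phi^2-\wg u^2\big)\dd\mu .
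\]
In the same way $-\int\eta\dd\nu\le\frac1{2\eps}\int(\wg\psi^2-\wg v^2)\dd\nu$, and \eqref{eq:two} follows.
\end{proof}

\begin{proposition}[Commutation]\label{prop:comm}
The heat flow preserves $\Lb$. For $f\in\Lb$ and $h>0$,
\begin{equation}\label{eq:comm}
\sfP_aQ_hf\le Q_{h\e^{K\tau}}\sfP_bf+\frac{\kappa\,\rmI_{-K}(\tau)}{h\tau}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $\eps>0$. For $r\in[0,1]$ let $J_r$ be the functional of Lemma~\ref{lem:two} with
\[
u=\sfP_{ar}Q_hf,\qquad v=\sfP_{br}f,\qquad\lambda=\lambda(r)=\e^{-K\tau r}/h,
\]
and let $H(r)=\max J_r$. We have $H(0)\le0$ by \eqref{eq:kant}. The uniform bounds on the maximizers show that $H$ is absolutely continuous.

Let $r$ be a point of differentiability of $H$ and of the two flows, and let $(\mu,\nu)$ be the maximizer given by the lemma. The function $r'\mapsto J_{r'}(\mu,\nu)$ touches $H$ from below at $r$. Therefore \eqref{eq:two} gives
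\[
H'(r)=a\int\Delta\sfP_{ar}Q_hf\dd\mu-b\int\Delta\sfP_{br}f\dd\nu+\frac{K\tau\lambda(r)}2W^2(\mu,\nu)\le\kappa\lambda(r).
\]
So $J_1\le\kappa\,\rmI_{-K}(\tau)/(h\tau)$ on $D(\ent)^2$. Letting $\eps\downarrow0$ and using Remark~\ref{rem:points}, we obtain \eqref{eq:comm} a.e.

For $a=b=t$, this bound and \eqref{eq:HJ} give
\[
\sfP_tf(x)-\sfP_tf(y)\le\frac{\e^{-2Kt}}{2h}\sfd^2(x,y)+\frac h2\Lip(f)^2\qquad\text{for a.e.\ }(x,y).
\]
Optimizing over rational $h$ shows that $\sfP_tf\in\Lb$.
\end{proof}

\subsection{Differentiation of the commutation inequality}

Differentiating \eqref{eq:comm} at $h=0$ would produce a slope of $f$, which can be larger than $\wg f$. The next lemma allows us to reach the weak gradient.

\begin{lemma}[Approximation by Hopf--Lax pairs]\label{lem:pairs}
Let $f\in\Lb$ and $g=\frac12\wg f^2$. There are $\psi_h\in\Lb$ such that
\[
\|(f-Q_h\psi_h)^+\|_1+\|(\psi_h-f-hg)^+\|_1=o(h)\qquad\text{as }h\downarrow0 .
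\]
\end{lemma}

\begin{proof}
Let $\Theta_h$ be the infimum of the left-hand side over $\Lb$. Then
\[
\Theta_h=\inf_{\psi}\ \sup_{0\le\rho,\sigma\le1}\int\big(\rho(f-Q_h\psi)+\sigma(\psi-f-hg)\big)\dd\m .
\]
The integral is convex in $\psi$, and linear and weak$^*$ continuous in $(\rho,\sigma)$. By Theorem~\ref{thm:minimax}, applied to its opposite, we may exchange the infimum and the supremum. The infimum over $\psi$ is $-\infty$ unless $\rho$ and $\sigma$ have the same integral. By \eqref{eq:kant} we get
\[
\Theta_h=\sup_\pi\int\Big(f(x)-f(y)-hg(y)-\frac{\sfd^2(x,y)}{2h}\Big)\dd\pi(x,y),
\]
where $\pi$ ranges over the nonnegative measures with both marginals at most $\m$.

Let $L=\Lip(f)$ and $h\le1$, and fix a ball $O$. The integrand is at most $hL^2/2$, and it is nonpositive where $\sfd(x,y)>2Lh$. So restricting $\pi$ to $\{y\in O,\ \sfd(x,y)\le2Lh\}$ lowers the integral by at most $hL^2\m(X\setminus O)/2$.

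If the restricted measure $\pi'$ is nonzero, apply Theorem~\ref{thm:rajala} to its normalized marginals and multiply back by its mass. We obtain a measure $\Pi$ on geodesics, of mass at most one, going from the second marginal of $\pi'$ to the first. Its time marginals are bounded by $C_O\m$, with $C_O$ independent of $h$ and $\pi$, and
\[
\int\ell^2\dd\Pi\le\int\sfd^2\dd\pi'\le4L^2h^2 .
\]
By Proposition~\ref{prop:calc}(d) and Young's inequality, the integral with respect to $\pi'$ is at most
\[
h\int\!\!\int_0^1\big(g(\gamma_r)-g(\gamma_0)\big)\dd r\dd\Pi\le h\big(2C_O\|g-\tilde g\|_1+2Lh\Lip(\tilde g)\big)
\]
for every $\tilde g\in\Lb$. Hence
\[
\limsup_{h\downarrow0}\frac{\Theta_h}h\le\frac{L^2}2\m(X\setminus O)+2C_O\|g-\tilde g\|_1 .
\]
Let $\tilde g\to g$ in $L^1$, and then let $O$ increase to $X$.
\end{proof}

\begin{proof}[Proof of {\rm(iv)}$\Rightarrow${\rm(i)}]
Only \eqref{eq:BE} remains to be proved. Let $f,g,\psi_h$ be as in Lemma~\ref{lem:pairs}, and let $t>0$ be a point of differentiability of $t\mapsto\sfP_tf$. Fix any linearization $P=\sfP_t^f(\wg f^2)$. Along some sequence $h\downarrow0$, the quotients $(\sfP_t(f+hg)-\sfP_tf)/h$ converge weakly$^*$ to $P/2$.

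Fix $\beta\in\R$, with $\beta=0$ if $N=\infty$. Apply \eqref{eq:comm} to $\psi_h$ with $a=t+\beta h$ and $b=t$. Write $h'=h\e^{K\tau}$, and let $C_h$ be the constant in \eqref{eq:comm}. As $h\downarrow0$ we have $\tau\to2t$, so
\[
\frac{h'}h\to\e^{2Kt},\qquad\frac{C_h}h\to\frac{N\beta^2\,\rmI_{-2K}(t)}{4t^2}=\frac{\beta^2}{2c(t)},
\]
where $c$ is the weight in the last assertion of Theorem~\ref{thm:main}. The second limit is read as $0$ when $N=\infty$.

Put $k_h=\sfP_t\psi_h\in\Lb$. By Lemma~\ref{lem:pairs} and the $L^1$ contraction of positive parts, there are $R_h\ge0$ with $\|R_h\|_1=o(h)$ such that
\[
\sfP_{t+\beta h}f-C_h-R_h\le Q_{h'}k_h\le k_h\le\sfP_t(f+hg)+R_h .
\]
The average $\bar k_h=\frac1{h'}\int_0^{h'}Q_rk_h\dd r$ lies between $Q_{h'}k_h$ and $k_h$, so it converges to $\sfP_tf$ in $L^1$. By \eqref{eq:jensen} and \eqref{eq:HJ},
\[
\frac{h'}{2h}\wg{\bar k_h}^2\le\frac{k_h-Q_{h'}k_h}h\le\frac{\sfP_t(f+hg)-\sfP_{t+\beta h}f+C_h+2R_h}h .
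\]
The right-hand side converges weakly in $L^1$ along our sequence. Truncating $\bar k_h$ at $\pm\|f\|_\infty$ gives convergence in $L^2$ and does not increase the weak gradient. Proposition~\ref{prop:calc}(b) therefore yields
\[
\frac{\e^{2Kt}}2\wg{\sfP_tf}^2\le\frac P2-\beta\,\Delta\sfP_tf+\frac{\beta^2}{2c(t)}\qquad\m\text{-a.e.}
\]
For $N=\infty$ this is \eqref{eq:BE}. For $N<\infty$ we obtain \eqref{eq:BE} by taking the infimum over rational $\beta$. This completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Quadratic energies}

Suppose that $\sfP$ is linear, and hence self-adjoint, and let $N=\infty$. Take $w=\phi-t\zeta$ in \eqref{eq:introEVI}, with $\zeta\in\Lb$. For probabilities $\rho\m$, with $\rho\in L^2$, and $\sigma\in D(\ent)$, formulas \eqref{eq:gibbs} and \eqref{eq:kant} give
\begin{multline*}
\Big(\int Q_1\phi\dd\sigma-\int\phi\,\sfP_t\rho\dd\m\Big)+t\Big(\int\zeta\,\sfP_t\rho\dd\m-\log\int\e^\zeta\dd\m\Big)\\
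\le\frac t{2\,\rmI_{2K}(t)}W^2(\rho\m,\sigma)+t\ent(\sigma).
\end{multline*}
The supremum of the left-hand side is $\frac12W^2(\sfP_t\rho\,\m,\sigma)+t\ent(\sfP_t\rho\,\m)$. We thus recover the integrated EVI of \cite[Sect.~11]{AES} for the distance $W$. The only step of this derivation that fails for nonlinear flows is the identity $\int\rho\,\sfP_tw\dd\m=\int w\,\sfP_t\rho\dd\m$.

\subsection{Normed spaces}

A convex body in $\R^n$, with any norm and the normalized Lebesgue measure, satisfies $\CD(0,\infty)$; see the concluding chapter of \cite{Vi}. So all the conditions of Theorem~\ref{thm:main} hold with $K=0$ and $N=\infty$.

Consider a square with the $\ell^\infty$ norm, and the uniform measures on two small squares which differ by a long horizontal translation. They have a midpoint concentrated on a horizontal line, hence of infinite entropy. So, in contrast with the linear theory, the gradient estimate cannot imply convexity along \emph{every} geodesic.

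\subsection{Vanishing energies}

Let $X=[0,1]$, and let $\m$ be a purely atomic probability with full support. Then $\Ch\equiv0$, see \cite[Sect.~4]{AGS1}, so $\sfP_t$ is the identity and $\BE(K,N)$ holds for all $K$ and $N$. The geodesic between two atoms passes through measures of infinite entropy, so $\CD(K,\infty)$ fails. The Sobolev-to-Lipschitz property therefore cannot be dropped from (i).

\end{document}
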